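\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbT}{\mathbb{T}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\SL}{\mathrm{SL}}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\setlist[enumerate]{label={\rm(\alph*)},itemsep=2pt}

\title[The Quasiperiodic XY Chain]{The Phase Diagram of the Anisotropic XY Chain\\ in an Almost Mathieu Field}
\author{Claude}
\date{Autonomous unpublished manuscript}

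\begin{document}

\begin{abstract}
We study the one-particle Hamiltonian of the XY chain, or equivalently of Kitaev's $p$-wave chain, with anisotropy $\gamma>0$ in the field $2\lambda\cos(2\pi(n\alpha+\theta))$. Numerical work has long predicted an extended phase and a localized phase, separated by a whole interval of critical couplings. We prove this prediction. For every irrational $\alpha$, the spectrum is purely absolutely continuous for almost every $\theta$ if $\lambda<|1-\gamma|$. If $|1-\gamma|\le\lambda\le1+\gamma$, it is a Cantor set of measure zero and is purely singular continuous for every $\theta$. For $\lambda>1+\gamma$ we find a sharp arithmetic transition between Anderson localization and singular continuous spectrum, which is governed by $2\alpha$ and not by $\alpha$. We also compute both nonnegative Lyapunov exponents on the spectrum. The proofs combine a sheared form of Aubry duality with Avila's global theory.
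\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The XY chain of Lieb, Schultz, and Mattis \cite{LSM} is one of the few quantum spin systems whose dynamics reduce exactly to a one-particle problem. The Jordan--Wigner transformation turns it into Kitaev's model of a $p$-wave superconducting wire \cite{Kitaev}. It has therefore become a standard test case, both for localization in many-body systems \cite{HSS,CS} and for the stability of Majorana modes in inhomogeneous wires \cite{CLCW,DSV}.

The one-particle Hamiltonian is a Jacobi matrix with $2\times2$ blocks. Suppose that the transverse field is $2\lambda\cos(2\pi(n\alpha+\theta))$. If the anisotropy $\gamma$ vanishes, the Hamiltonian splits into two almost Mathieu operators, and there is a single transition at $\lambda=1$; see \cite{Jit99,AYZ}, and \cite{Kach} for the spin chain. Anisotropy couples the two operators and changes the picture. Numerical studies going back to \cite{SD,KS} indicate that the critical point opens into a critical \emph{phase}. The conjectured diagram \cite{CLCW,WLXH,WWC} has no mobility edges: all states are extended for $\lambda<|1-\gamma|$, critical for $|1-\gamma|<\lambda<1+\gamma$, and localized for $\lambda>1+\gamma$.

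The rigorous results known to us concern localization only. Klein \cite{Klein} treated quasiperiodic block Jacobi matrices at large coupling. Han and Schlag \cite{HS} proved localization for the anisotropic chain, for almost every frequency, in the regime of positive Lyapunov exponents. These results do not say where that regime begins, and they do not address the other two phases. Here we establish the whole diagram, including the behavior on both phase boundaries. We also find an arithmetic transition inside the localized phase which differs from that of the almost Mathieu operator.

The guiding idea comes from the work of Cedzich, Fillman, and Ong \cite{CFO} on the unitary almost Mathieu operator. They regard their model as an element of the rotation algebra in which the shift and the potential carry separate coupling constants. Aubry duality is then a change of representation. They locate the phases by comparing the growth of a regularized cocycle at large imaginary phase with the Jensen integral of the denominator that was removed, and they exclude critical eigenvalues by a reflection symmetry. We follow this plan for a different element of the algebra.

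There are three obstacles. First, the transfer matrices of the chain are $4\times4$, and the usual duality does not reduce their size. We use a sheared representation instead, in which the square of the Hamiltonian becomes dual to a scalar Jacobi matrix with frequency $2\alpha$. For the almost Mathieu operator, this is the chiral gauge of Jitomirskaya and Krasovsky \cite{JKr}; see also \cite{MZ,BJK}. Our Jacobi matrix resembles the extended Harper model \cite{JM,AJM}, but its couplings are complex.

Second, this Jacobi matrix has zero Lyapunov exponent on the spectrum for all parameters, and it is subcritical in both the extended and the localized phase. What separates these phases is the winding number of its off-diagonal coefficient. Winding numbers play a related role in \cite{AJM}, and the passage from reducibility to localization goes back to \cite{AYZ,JKa}. We treat both phases at once, by conditioning the spectral measures on the energy.

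Third, the Jacobi matrix is not itself reflection symmetric. We recover a substitute from the off-diagonal structure of the Hamiltonian. This excludes eigenvalues at every phase, and extends Jitomirskaya's theorem for the critical almost Mathieu operator \cite{Jit21}.

Section~\ref{sec:results} defines the model and states the results. Duality is established in Section~\ref{sec:duality}, and the cocycles are analyzed in Section~\ref{sec:cocycle}. Sections~\ref{sec:cont}--\ref{sec:noncritical} draw the spectral conclusions.

\section{Model and Results}\label{sec:results}

\subsection{Setting}

We write $\bbT=\bbR/\bbZ$, $\ee(x)=e^{2\pi ix}$, $\|x\|_\bbT=\operatorname{dist}(x,\bbZ)$, and $\log^+=\max\{0,\log\}$. Inner products are antilinear in the first entry. Throughout, $\gamma,\lambda>0$ and $\alpha$ is irrational.

On $\ell^2(\bbZ)$, let $(S\psi)_n=\psi_{n+1}$, and let $v_\theta$ be multiplication by $2\lambda\cos(2\pi(n\alpha+\theta))$. Consider the spin chain with formal Hamiltonian
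\[
-\sum_n\big[(1+\gamma)\sigma^x_n\sigma^x_{n+1}+(1-\gamma)\sigma^y_n\sigma^y_{n+1}\big]+\sum_n2\lambda\cos(2\pi(n\alpha+\theta))\,\sigma_n^z .
\]
Its one-particle Hamiltonian \cite{LSM,HSS} is
\begin{equation}\label{eq:H}
H_\theta=\begin{bmatrix}S+S^*+v_\theta&\gamma(S-S^*)\\-\gamma(S-S^*)&-(S+S^*+v_\theta)\end{bmatrix}
\quad\text{on }\ell^2(\bbZ)\oplus\ell^2(\bbZ).
\end{equation}
By minimality, the spectrum $\Sigma$ of $H_\theta$ does not depend on $\theta$. Put
\[
a=1+\gamma,\qquad b=1-\gamma,\qquad\text{so that }|b|<a .
\]
In the basis $(1,\pm1)/\sqrt2$ of $\bbC^2$, which we use from now on,
\begin{equation}\label{eq:D}
H_\theta=\begin{bmatrix}0&D_\theta^*\\D_\theta&0\end{bmatrix},\qquad D_\theta=aS+bS^*+v_\theta .
\end{equation}
Let $K_\theta=D_\theta^*D_\theta$, and denote its spectrum by $\Sigma_K$. The reflection $(R\psi)_n=\psi_{-n}$ satisfies $RD_\theta R=D_{-\theta}^*$. Therefore
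\begin{equation}\label{eq:square}
H_\theta^2=K_\theta\oplus RK_{-\theta}R,\qquad\Sigma=\{\pm\sqrt E:E\in\Sigma_K\}.
\end{equation}
Null sets and countable sets are preserved by squaring and by taking square roots. Hence it suffices to prove our statements on the spectral type, and on the decay of eigenvectors, for $K_\theta$.

If $\gamma\neq1$, the equation $H_\theta\Psi=E\Psi$ is governed by the transfer matrix
\begin{equation}\label{eq:M}
M_E(\theta)=\begin{bmatrix}P^{-1}\big(E\sigma^x-2\lambda\cos(2\pi\theta)\big)&-P^{-1}P'\\ I&0\end{bmatrix},
\quad P=\diag(a,b),\quad P'=\diag(b,a).
\end{equation}
For real $E$, the Lyapunov exponents of the cocycle $(\alpha,M_E)$ are $\pm\ell_1(E)$ and $\pm\ell_2(E)$, with $\ell_1\ge\ell_2\ge0$.

Finally, for irrational $\omega$ with continued fraction denominators $q_k$, let
\[
\beta(\omega)=\limsup_{k\to\infty}\frac{\log q_{k+1}}{q_k}=\limsup_{m\to\infty}\frac{-\log\|m\omega\|_\bbT}{m}.
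\]

\subsection{Results}

We begin with the spectral type.

\begin{theorem}\label{t:main}
Let $\gamma,\lambda>0$, and let $\alpha$ be irrational.
\begin{enumerate}
\item If $\lambda<|1-\gamma|$, then $H_\theta$ has purely absolutely continuous spectrum for a.e.\ $\theta$.
\item If $|1-\gamma|\le\lambda\le1+\gamma$, then $\Sigma$ is a Cantor set of Lebesgue measure zero.
\item If $|1-\gamma|\le\lambda\le1+\gamma$, then $H_\theta$ has purely singular continuous spectrum for every $\theta$.
\item If $\lambda>1+\gamma$ and $\beta(2\alpha)<\log\frac{\lambda}{1+\gamma}$, then for a.e.\ $\theta$, $H_\theta$ has pure point spectrum and all its eigenvectors decay exponentially.
\item If $\lambda>1+\gamma$ and $\beta(2\alpha)>\log\frac{\lambda}{1+\gamma}$, then $H_\theta$ has no eigenvalues for any $\theta$, and it has purely singular continuous spectrum for a.e.\ $\theta$.
\end{enumerate}
\end{theorem}

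\begin{theorem}\label{t:LE}
If $\gamma\ne1$, then for every irrational $\alpha$ and every $E\in\Sigma$,
\[
\ell_1(E)=\log^+\frac{\lambda}{|1-\gamma|},\qquad\ell_2(E)=\log^+\frac{\lambda}{1+\gamma}.
\]
\end{theorem}

\begin{remark}
\leavevmode
\begin{enumerate}
\item The extended, critical, and localized phases are those in which two, one, and none of the exponents $\ell_1,\ell_2$ vanish, apart from the boundary value $\lambda=|1-\gamma|$.
\item We have $\beta(\alpha)\le\beta(2\alpha)\le2\beta(\alpha)$. So Theorem~\ref{t:main}(d) applies for all $\lambda>1+\gamma$ when $\beta(\alpha)=0$, and in particular when $\alpha$ is Diophantine.
\item For $\gamma=0$ the arithmetic transition occurs at $\beta(\alpha)=\log\lambda$ \cite{AYZ}. If the limit superior defining $\beta(\alpha)$ is attained along even denominators, then $\beta(2\alpha)=2\beta(\alpha)$. For such $\alpha$ and $\beta(\alpha)<\log\lambda<2\beta(\alpha)$, the isotropic chain is localized for a.e.\ $\theta$, but every small $\gamma>0$ removes all eigenvalues.
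\item We do not treat the line $\beta(2\alpha)=\log\frac{\lambda}{1+\gamma}>0$, and we do not know whether Theorem~\ref{t:main}(a) holds for every $\theta$. Our reduction also requires that the field have no constant term.
\end{enumerate}
\end{remark}

The proofs have two main ingredients. The first is a duality. Put $\omega=2\alpha$ and $x_k=x+k\omega$, and define
\begin{equation}\label{eq:cw}
g_s(x)=\lambda+s\,\ee(-x),\qquad c(x)=g_b(x)\,g_a(x+\alpha),\qquad w(x)=|g_a(x-\alpha)|^2+|g_b(x)|^2 .
\end{equation}
We introduce Jacobi matrices $J_x$ on $\ell^2(\bbZ)$ and operators $\widehat K_t$ on $L^2(\bbT)$ by
\begin{align}
(J_x\varphi)_k&=c(x_k)\varphi_{k+1}+\overline{c(x_{k-1})}\varphi_{k-1}+w(x_k)\varphi_k,\label{eq:J}\\
(\widehat K_tf)(x)&=\ee(t)c(x)f(x+\omega)+\ee(-t)\overline{c(x-\omega)}f(x-\omega)+w(x)f(x).\label{eq:Khat}
\end{align}
Let $\mu_t$ be the spectral measure of $\widehat K_t$ for the constant function $1$, and let $N=\int_\bbT\mu_t\,dt$. Let $\calF_\theta:\ell^2(\bbZ)\to L^2(\bbT)$ be the unitary map
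\[
(\calF_\theta\psi)(x)=\sum_n\psi_n\,\ee\big(n(x-\theta)-\tfrac12n(n+1)\alpha\big).
\]

\begin{theorem}[Sheared duality]\label{t:duality}
\leavevmode
\begin{enumerate}
\item We have $\calF_\theta K_\theta\calF_\theta^*=\widehat K_{2\theta}$. The spectral measure of $K_\theta$ for $\delta_n$ is $\mu_{2\theta+n\omega}$.
\item $\widehat K_tf=Ef$ holds if and only if $\varphi_k=\ee(kt)f(x_k)$ solves $J_x\varphi=E\varphi$ for a.e.\ $x$.
\item For every $k\in\bbZ$ and every Borel set $X\subseteq\bbR$,
\begin{equation}\label{eq:dualmeasure}
\int_\bbT\ee(-kt)\,\mu_t(X)\,dt=\int_\bbT\langle\delta_0,\chi_X(J_x)\delta_k\rangle\,dx .
\end{equation}
In particular, $N$ is the density of states measure of both $K$ and $J$, and $\sigma(J_x)=\Sigma_K$.
\end{enumerate}
\end{theorem}

The second ingredient is a description of the cocycle of $J$. Let $c^\dagger(x)=\overline{c(\bar x)}$ and
\begin{equation}\label{eq:A}
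A_E(x)=\begin{bmatrix}E-w(x)&-c^\dagger(x-\omega)\\c(x)&0\end{bmatrix}.
\end{equation}
Let $\Lambda_E(y)$ be the top Lyapunov exponent of $(\omega,A_E(\cdot+iy))$. Using Jensen's formula, set
\begin{equation}\label{eq:tau}
\begin{split}
\Lambda_*&=\int_\bbT\log|c|\,dx=\log\max\{a,\lambda\}+\log\max\{|b|,\lambda\},\\
\tau&=\Lambda_*-\log(a\lambda)=\log^+\frac\lambda a+\log^+\frac{|b|}\lambda .
\end{split}
\end{equation}
The Lyapunov exponent of $J$ is $\Lambda_E(0)-\Lambda_*$. Note that $\tau=0$ exactly when $|b|\le\lambda\le a$.

\begin{theorem}\label{t:cocycle}
Let $E\in\Sigma_K$.
\begin{enumerate}
\item $\Lambda_E(0)=\Lambda_*$.
\item If $\tau=0$, then $\Lambda_E(y)\ge\Lambda_*+2\pi|y|$ for all $y$.
\item If $\tau>0$, then $\Lambda_E(y)=\Lambda_*$ whenever $2\pi|y|<\tau$.
\end{enumerate}
\end{theorem}

\section{Aubry Duality in a Sheared Gauge}\label{sec:duality}

Let $V$ be multiplication by $\ee(n\alpha+\theta)$. Then $D_\theta=aS+bS^*+\lambda(V+V^*)$ lies in the rotation algebra generated by $S$ and $V$. The usual Aubry duality diagonalizes $S$. We diagonalize $Y=SV^*$ instead. The reason is the identity
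\begin{equation}\label{eq:shear}
D_\theta=(\lambda+aY)V+V^*(\lambda+bY^*),
\end{equation}
which shows that $D_\theta^*D_\theta$ involves only $V^2$, $V^{-2}$, and functions of $Y$.

\begin{proof}[Proof of Theorem~\ref{t:duality}]
(a) Evaluating on the vectors $\delta_n$, we find
\[
(\calF_\theta V\calF_\theta^*f)(x)=\ee(\theta)f(x+\alpha),\qquad(\calF_\theta S\calF_\theta^*f)(x)=\ee(-x)\ee(\theta)f(x+\alpha).
\]
Thus $Y$ becomes multiplication by $\ee(-x)$, and \eqref{eq:shear} becomes
\begin{equation}\label{eq:Dhat}
(\calF_\theta D_\theta\calF_\theta^*f)(x)=\ee(\theta)g_a(x)f(x+\alpha)+\ee(-\theta)\overline{g_b(x-\alpha)}f(x-\alpha).
\end{equation}
Suppressing $\calF_\theta$, we have $D_\theta=g_aV+V^*\overline{g_b}$, and so
\[
K_\theta=g_bVg_aV+(g_bVg_aV)^*+V^*|g_a|^2V+|g_b|^2=\widehat K_{2\theta}.
\]
The second claim follows from $\calF_\theta\delta_0=1$ and $S^nK_\theta S^{-n}=K_{\theta+n\alpha}$.

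(b) For $\varphi_k=\ee(kt)f(x_k)$, the definitions give $(J_x\varphi)_k=\ee(kt)(\widehat K_tf)(x_k)$.

(c) Iterating the last identity with $f=1$, we get for every polynomial $F$
\[
\int F\,d\mu_t=\sum_k\ee(kt)\int_\bbT\langle\delta_0,F(J_x)\delta_k\rangle\,dx,
\]
where the sum is finite. Hence the two compactly supported measures in \eqref{eq:dualmeasure} have the same moments, and they agree. The case $k=0$ identifies the densities of states. By minimality, the spectrum of each $K_\theta$ and each $J_x$ is the support of $N$.
\end{proof}

We also record the action of the reflection. Replacing $n$ by $-n$ in the definition of $\calF_\theta$ gives
\begin{equation}\label{eq:reflection}
(\calF_{-\theta}R\psi)(x)=(\calF_\theta\psi)(\alpha-x).
\end{equation}

\section{Cocycle Dynamics}\label{sec:cocycle}

\subsection{Background on Analytic Cocycles and Jacobi Matrices}

In this subsection $\omega$ is any irrational number. For a matrix-valued trigonometric polynomial $A$, let $L_1(y)\ge L_2(y)\ge\cdots$ be the Lyapunov exponents of $(\omega,A(\cdot+iy))$. We assume that $L_1$ is finite. The cocycle is called \emph{dominated} if it has a continuous invariant splitting into a line and a complement, such that some iterate expands the line strictly more than any vector of the complement. This line field is unique. We write $\deg$ for the winding number.

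\begin{theorem}[\cite{Avila,JM,AJS}]\label{t:global}
\leavevmode
\begin{enumerate}
\item The exponents depend continuously on $A$ in the analytic topology. The function $L_1(y)$ is convex and piecewise affine.
\item Suppose that $L_1(y_0)>L_2(y_0)$ and that $L_1$ is affine near $y_0$. Then $(\omega,A(\cdot+iy_0))$ is dominated. If $s$ is a continuous nonvanishing section of the dominant line and $A(x+iy_0)s(x)=m(x)s(x+\omega)$, then the slope of $L_1$ at $y_0$ is $-2\pi\deg m$.
\end{enumerate}
\end{theorem}

The following consequence includes Herman's lower bound \cite{Herman}.

\begin{lemma}\label{l:asymptote}
Let $A(x)=A_-\ee(-x)+A_0+A_+\ee(x)$, where $A_+$ and $A_-$ both have spectral radius $r>0$. Then $L_1(y)\ge\log r+2\pi|y|$, and all slopes of $L_1$ lie in $[-2\pi,2\pi]$. At a point $y$ where a one-sided slope equals $\pm2\pi$, we have $L_1(y)=\log r\pm2\pi y$. In particular, if $L_1(0)>\log r$, then both one-sided slopes at $0$ lie in $(-2\pi,2\pi)$.
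\end{lemma}

\begin{proof}
As $y\to\pm\infty$, the matrix $e^{-2\pi|y|}A(x+iy)$ tends to $\ee(\mp x)A_\mp$. By continuity, $L_1(y)-2\pi|y|\to\log r$. All the claims follow from convexity.
\end{proof}

Now consider a family \eqref{eq:J} with arbitrary analytic $c\not\equiv0$ and real analytic $w$. Define $N$, $A_E$, $\Lambda_E$, and $\Lambda_*=\int\log|c|$ as before. If $c$ has no zero on $\bbT$, then $|c|$ extends analytically as $\sqrt{cc^\dagger}$, and we set
\[
A^{\bbR}_E(x)=\frac{1}{\sqrt{|c|(x)\,|c|(x-\omega)}}\begin{bmatrix}E-w(x)&-|c|(x-\omega)\\|c|(x)&0\end{bmatrix}\in\SL(2,\bbR).
\]
On a strip $|\im x|<h$ without zeros of $cc^\dagger$, the matrix $\diag(1,(c/|c|)(x-\omega))$ conjugates $A_E$ to $A_E^\bbR$ up to the scalar factor. Also $\log|c|$ is holomorphic and periodic on this strip. Therefore, for $|y|<h$,
\begin{equation}\label{eq:real}
\int_\bbT\log|\det A_E(x+iy)|\,dx=2\Lambda_*,\qquad L_1\big(\omega,A_E^\bbR(\cdot+iy)\big)=\Lambda_E(y)-\Lambda_* .
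\end{equation}
We say that $E$ is \emph{reducible to rotations} in a strip if
\begin{equation}\label{eq:rot}
A_E^\bbR(x)B(x)=B(x+\omega)\begin{bmatrix}\cos2\pi\vartheta(x)&-\sin2\pi\vartheta(x)\\ \sin2\pi\vartheta(x)&\cos2\pi\vartheta(x)\end{bmatrix}
\end{equation}
for some $B:\bbT\to\SL(2,\bbR)$ and $\vartheta:\bbT\to\bbR$ that extend holomorphically to the strip. It is no restriction to take $\vartheta$ periodic, because $A_E^\bbR$ is homotopic to a constant.

\begin{theorem}\label{t:jacobi}
\leavevmode
\begin{enumerate}
\item {\rm(Thouless formula; Marx \cite{Marx}.)} We have $\Lambda_E(0)=\int\log|E-E'|\,dN(E')$. If $(\omega,A_E)$ is dominated, then $E$ is not in the spectrum.
\item {\rm(Kotani theory and \cite{Dom}; see \cite{BHJ}.)} If $c$ has a zero on $\bbT$, then the set $\{E\in\bbR:\Lambda_E(0)=\Lambda_*\}$ has Lebesgue measure zero.
\item {\rm(\cite{AK,AFK}; see \cite{AJM}.)} If $c$ has no zero on $\bbT$, then Lebesgue almost every $E$ with $\Lambda_E(0)=\Lambda_*$ is reducible to rotations in some strip.
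\end{enumerate}
Suppose now that $w$ and $c$ are holomorphic and $cc^\dagger\neq0$ in $|\im x|<h$, and that $\Lambda_E(y)=\Lambda_*$ for all $|y|<h$ and all $E$ in the spectrum.
\begin{enumerate}[resume]
\item {\rm(\cite{AJM}, with the almost reducibility theorem \cite{ARC1,ARC2}.)} For a.e.\ $x$, the spectrum of $J_x$ is purely absolutely continuous.
\item {\rm(\cite[Section~4]{AYZ}.)} If $\beta(\omega)>0$ and $h'<h$, then $N$-almost every $E$ is reducible to rotations in $|\im x|<h'$.
\end{enumerate}
\end{theorem}

Part (e) is written in \cite{AYZ} for the almost Mathieu cocycle, but it combines two results on general cocycles. By \cite{ARC1}, for small $\varepsilon>0$ and infinitely many $q$, a conjugacy of norm $e^{O(\varepsilon q)}$, and hence of degree $O(q)$, brings the cocycle within $e^{-\varepsilon q}$ of a constant rotation on a slightly narrower strip. If the rotation number is Diophantine with respect to $\omega$, then its Diophantine constant deteriorates only polynomially in $q$, and the local theorem of \cite{AFK,HY} applies. The Diophantine condition holds $N$-almost everywhere, since the rotation number is an affine function of $N(-\infty,E]$. We use part (e) only for Theorem~\ref{t:main}(d) with $\beta(\alpha)>0$.

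\subsection{The Dual Cocycle}

We return to \eqref{eq:cw} and $\omega=2\alpha$. The zeros of $cc^\dagger$ lie on the lines $2\pi|\im x|=|\log(\lambda/a)|$ and, if $b\neq0$, on the lines $2\pi|\im x|=|\log(\lambda/|b|)|$. So $c$ has a real zero exactly when $\lambda\in\{a,|b|\}$. If $\tau>0$, then $cc^\dagger$ has no zeros in $2\pi|\im x|<\tau$.

\begin{proof}[Proof of Theorem~\ref{t:cocycle}]
Conjugating $A_E$ by $\diag(1,\ee(x-\omega))$ replaces $c$ by
\[
\ee(x)c(x)=\lambda^2\ee(x)+\lambda\big(b+a\ee(-\alpha)\big)+ab\,\ee(-\alpha)\ee(-x),
\]
and does not change $\Lambda_E$. The new cocycle has the form required in Lemma~\ref{l:asymptote}, with
\[
A_+=\begin{bmatrix}-\lambda(a\ee(-\alpha)+b)&-ab\,\ee(-\alpha)\\\lambda^2&0\end{bmatrix},\qquad
A_-=\begin{bmatrix}-\lambda(a\ee(\alpha)+b)&-\lambda^2\ee(2\alpha)\\ab\,\ee(-\alpha)&0\end{bmatrix}.
\]
The eigenvalues of $A_\pm$ are $-\lambda a\,\ee(\mp\alpha)$ and $-\lambda b$. Thus $\log r=\log(a\lambda)=\Lambda_*-\tau$, and the lemma gives (b).

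(a) At $y=0$ we have $L_1+L_2=\int\log|\det A_E|=2\Lambda_*$, so $\Lambda_E(0)\ge\Lambda_*$. Suppose that the inequality is strict. Then $L_1(y)>L_2(y)$ for small $|y|$, and both one-sided slopes of $\Lambda_E$ at $0$ belong to $2\pi\bbZ$ by Theorem~\ref{t:global}(b). Since $\Lambda_E(0)>\log r$, Lemma~\ref{l:asymptote} forces both slopes to vanish. So $\Lambda_E$ is affine near $0$, and $(\omega,A_E)$ is dominated. By Theorem~\ref{t:jacobi}(a), this contradicts $E\in\Sigma_K$.

(c) For $2\pi|y|<\tau$, we have $L_1(y)+L_2(y)=2\Lambda_*$ by \eqref{eq:real}. Hence $\Lambda_E\ge\Lambda_*$ in this range, with equality at $0$. If equality failed somewhere in the range, there would be a subinterval on which $\Lambda_E>\Lambda_*$ and $\Lambda_E$ is affine with nonzero slope. There $L_1>L_2$, so the slope is $\pm2\pi$. Lemma~\ref{l:asymptote} then gives $\Lambda_E(y)=\Lambda_*-\tau\pm2\pi y<\Lambda_*$, which is a contradiction.
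\end{proof}

\subsection{The Lyapunov Exponents of the Chain}

\begin{proof}[Proof of Theorem~\ref{t:LE}]
Let $N_H$ be the density of states measure of $H$, normalized to have mass one. It is even, and by \eqref{eq:square} its image under squaring is $N$. The hopping matrix in \eqref{eq:H} has determinant $-ab$. The Thouless formula for block Jacobi matrices \cite{KoSi,CS} therefore reads
\[
\ell_1(E)+\ell_2(E)=2\int\log|E-E'|\,dN_H(E')-\log|ab|=\int\log|E^2-E'|\,dN(E')-\log|ab|.
\]
For $E\in\Sigma$, the last integral equals $\Lambda_*$ by Theorems~\ref{t:jacobi}(a) and \ref{t:cocycle}(a). Thus
\begin{equation}\label{eq:sum}
\ell_1(E)+\ell_2(E)=\log^+(\lambda/a)+\log^+(\lambda/|b|).
\end{equation}
Lemma~\ref{l:asymptote} applies to $M_E$ with $A_\pm=-\lambda\diag(a^{-1},b^{-1},0,0)$, so $\ell_1\ge\log^+(\lambda/|b|)$. If $\lambda\le a$, the theorem follows from \eqref{eq:sum} and $\ell_2\ge0$.

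Let $\lambda>a$, and suppose that $\ell_1>\log(\lambda/|b|)$. Then $\ell_1>\ell_2$ by \eqref{eq:sum}. Hence $(\alpha,M_E(\cdot+iy))$ is dominated for small $y\neq0$. Fix such a $y$ and omit it from the notation. With $\Gamma=\diag(1,-1,-1,1)$, formula \eqref{eq:M} gives
\[
M_E(\theta+\tfrac12)=-\Gamma M_E(\theta)\Gamma .
\]
By uniqueness, $\Gamma$ maps the dominant line at $\theta$ to the dominant line at $\theta+\frac12$. Choose a continuous nonvanishing section $s$ on $[0,\frac12]$ with $s(\frac12)=\Gamma s(0)$, and extend it by $s(\theta+\frac12)=\Gamma s(\theta)$. Since $\Gamma^2=I$, it has period one. Its multiplier satisfies $m(\theta+\frac12)=-m(\theta)$, so $\deg m$ is odd. By Theorem~\ref{t:global}(b), the one-sided slopes of $L_1$ at $0$ are odd multiples of $2\pi$. This contradicts Lemma~\ref{l:asymptote}. So $\ell_1=\log(\lambda/|b|)$, and \eqref{eq:sum} gives $\ell_2$.
\end{proof}

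\section{Absence of Eigenvalues}\label{sec:cont}

\subsection{Weighted Rotations}

For an analytic function $W:\bbT\to\{|z|=1\}$, define a unitary operator on $L^2(\bbT)$ by
\[
(T_Wf)(x)=W(x)f(x+\omega).
\]
The next lemma is classical; see for instance \cite{ILR}. We write $\eta^{(n)}(x)=\sum_{k=0}^{n-1}\eta(x_k)$ for Birkhoff sums.

\begin{lemma}\label{l:weighted}
\leavevmode
\begin{enumerate}
\item If $\deg W\neq0$, then $T_W$ has purely absolutely continuous spectrum.
\item If $\deg W=0$, then $T_W$ has purely singular spectrum.
\item Let $W=\ee(\eta)$, where $\eta$ is periodic and holomorphic in $|\im x|<h$, and $\beta(\omega)<2\pi h$. Then $W(x)=\ee(t_0)\zeta(x+\omega)/\zeta(x)$ for some $t_0\in\bbT$ and some analytic $\zeta$ with $|\zeta|=1$. Moreover, $T_W$ has pure point spectrum, with eigenvalues $\ee(t_0+m\omega)$, $m\in\bbZ$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) For $n\geq1$ we have $(T_W^nf)(x)=\ee(\Phi_n(x))f(x_n)$, where $\Phi_n'/n\to\deg W$ uniformly and $\Phi_n''=O(n)$. If $f$ is a trigonometric polynomial, one integration by parts gives $\langle f,T_W^nf\rangle=O(1/n)$. So the spectral measure of $f$ has an $L^2$ density, and such $f$ are dense.

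(b) Write $W=\ee(t_0+\eta)$ with $\int\eta=0$. Then $\eta^{(q_k)}\to0$ uniformly. This is clear for trigonometric polynomials, and it follows in general from the Denjoy--Koksma inequality. Hence $\ee(-q_kt_0)T_W^{q_k}\to I$ strongly. By the Riemann--Lebesgue lemma, the absolutely continuous subspace is trivial.

(c) Put $t_0=\int\eta$. Since $\beta(\omega)<2\pi h$, the equation $\xi(x+\omega)-\xi(x)=\eta(x)-t_0$ has a real analytic solution, given by its Fourier series. Take $\zeta=\ee(\xi)$. The functions $\ee(mx)/\zeta(x)$ form an eigenbasis.
\end{proof}

The weight that matters in this section is $Q=\bar c/c$. The function $\overline{g_s}/g_s$ has degree $0$ if $|s|<\lambda$ and degree $2$ if $|s|>\lambda$. If $s=\pm\lambda$, it equals $\pm\ee(x)$. Thus $Q$ is always analytic on $\bbT$, and
\begin{equation}\label{eq:degQ}
\deg Q\neq0\quad\text{if and only if}\quad\lambda\le a .
\end{equation}

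\subsection{The Reflection Argument}

The following proposition gives an obstruction to eigenvalues that depends neither on the energy nor on the phase.

\begin{prop}\label{p:obstruction}
Suppose that $K_\theta$ has an eigenvalue for some $\theta$. Then there are a constant $\kappa$ and a measurable function $u:\bbT\to\{|z|=1\}$ such that
\begin{equation}\label{eq:cohom}
u(x+\omega)=\kappa\,Q(x)u(x)\quad\text{for a.e.\ }x.
\end{equation}
\end{prop}

\begin{proof}
Let $K_\theta\psi=E\psi$ with $\psi\ne0$. Put $t=2\theta$, $f=\calF_\theta\psi$, and $p=\calF_\theta D_\theta\psi$. For a.e.\ $x$, the sequence $\varphi_k(x)=\ee(kt)f(x_k)$ solves $J_x\varphi=E\varphi$. By ergodicity it is not identically zero. Also $c(x_k)\neq0$ for all $k$, so a solution is determined by its values at $0$ and $1$. Note that
\begin{equation}\label{eq:covariance}
\varphi_{k+1}(x)=\ee(t)\varphi_k(x+\omega).
\end{equation}
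The current $\im\big(c(x_k)\varphi_{k+1}\overline{\varphi_k}\big)$ of a solution does not depend on $k$. By \eqref{eq:covariance} and ergodicity, it equals a constant $j$ for a.e.\ $x$. Evaluate \eqref{eq:Dhat} at $x+\alpha$, multiply by $\ee(\theta)g_b(x)\overline{f(x)}$, and take imaginary parts. This gives
\begin{equation}\label{eq:current}
j=\im\Big(\ee(\theta)\,g_b(x)\,p(x+\alpha)\,\overline{f(x)}\Big)\quad\text{for a.e.\ }x .
\end{equation}

\smallskip
\noindent\textbf{Case 1: $j=0$.} Define $Q_k$ by $Q_0=1$ and $Q_{k+1}=Q(x_k)Q_k$. Then $\varphi^*_k=Q_k\overline{\varphi_k}$ also solves $J_x\varphi^*=E\varphi^*$, and
\[
c(x)\big(\varphi_1\varphi_0^*-\varphi_0\varphi_1^*\big)=2ij=0 .
\]
Hence $\varphi(x)=u(x)\varphi^*(x)$, where $u$ is measurable and $|u|=1$. We have $\varphi^*_{k+1}(x)=\ee(-t)Q(x)\varphi^*_k(x+\omega)$. Comparison with \eqref{eq:covariance} gives \eqref{eq:cohom} with $\kappa=\ee(-2t)$.

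\smallskip
\noindent\textbf{Case 2: $j\neq0$.} Then $p\neq0$ by \eqref{eq:current}, so $E>0$. Let $\tilde\psi=RD_\theta\psi$. From $RD_\theta R=D_{-\theta}^*$ we get
\[
D_{-\theta}\tilde\psi=ER\psi,\qquad K_{-\theta}\tilde\psi=E\tilde\psi .
\]
Define $\tilde f,\tilde p,\tilde\varphi,\tilde j$ from $\tilde\psi$ and $-\theta$ as above. By \eqref{eq:reflection}, $\tilde f(x)=p(\alpha-x)$ and $\tilde p(x)=Ef(\alpha-x)$. Now use \eqref{eq:current} for $\tilde\psi$ at the point $-x$. Since $g_b(-x)=\overline{g_b(x)}$, we obtain
\[
\tilde j=E\im\Big(\ee(-\theta)\,\overline{g_b(x)}\,f(x)\,\overline{p(x+\alpha)}\Big)=-Ej .
\]
Thus $\varphi(x)$ and $\tilde\varphi(x)$ solve the same equation and carry currents of opposite signs. They are therefore linearly independent, and
\[
u_0(x)=c(x)\big(\varphi_1\tilde\varphi_0-\varphi_0\tilde\varphi_1\big)\neq0\quad\text{for a.e.\ }x .
\]
The difference equation at $k=1$ gives
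\[
c(x_1)\big(\varphi_2\tilde\varphi_1-\varphi_1\tilde\varphi_2\big)=\overline{c(x)}\big(\varphi_1\tilde\varphi_0-\varphi_0\tilde\varphi_1\big)=Q(x)u_0(x).
\]
The left side equals $u_0(x+\omega)$, by \eqref{eq:covariance} and its analogue for $\tilde\varphi$, in which $t$ is replaced by $-t$. So $u=u_0/|u_0|$ satisfies \eqref{eq:cohom} with $\kappa=1$.
\end{proof}

\begin{coro}\label{c:noeigen}
If $\lambda\le a$, then $K_\theta$ has no eigenvalues for any $\theta$.
\end{coro}

\begin{proof}
A solution of \eqref{eq:cohom} is an eigenfunction of $T_{\overline Q}$. There are none, by \eqref{eq:degQ} and Lemma~\ref{l:weighted}(a).
\end{proof}

\subsection{Liouville Frequencies}

\begin{prop}\label{p:liouville}
If $\lambda>a$ and $\beta(\omega)>\tau=\log(\lambda/a)$, then $K_\theta$ has no eigenvalues for any $\theta$.
\end{prop}

\begin{proof}
We show that \eqref{eq:cohom} has no solution. Expanding $\log c$, we find $Q=e^{i\eta}$ with
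\[
\eta(x)=2\sum_{m\ge1}\frac{(-1)^m}{m}\im\big(r_m\ee(-mx)\big),\qquad r_m=\Big(\frac a\lambda\Big)^m\ee(-m\alpha)+\Big(\frac b\lambda\Big)^m .
\]
Because $|b|<a$, we have $|r_m|=e^{-\tau m}(1+o(1))$.

Fix $\beta'$ with $\tau<\beta'<\beta(\omega)$. Let $q\to\infty$ through continued fraction denominators of $\omega$ with $\|q\omega\|_\bbT\le e^{-\beta'q}$, and put $n=q\lfloor e^{\tau q}\rfloor$. Then both $q\|n\omega\|_\bbT$ and $n\|q\omega\|_\bbT$ tend to zero. Passing from $\eta$ to $\eta^{(n)}$ multiplies $r_m$ by $d_m=\sum_{k=0}^{n-1}\ee(-mk\omega)$. There are three ranges of $m$.
\begin{itemize}
\item For $m=q$, we have $d_q=n(1+o(1))$. This term has amplitude $2|r_qd_q|/q=2+o(1)$.
\item For $m<2q$ with $m\neq q$, we have $\|m\omega\|_\bbT\ge1/(2q)$ once $q$ is large. So $|d_m|\le Cmq\|n\omega\|_\bbT$, and these terms sum to $O(q\|n\omega\|_\bbT)$.
\item For $m\ge2q$, we use $|d_m|\le n$. These terms sum to $O(e^{-\tau q})$.
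\end{itemize}
Hence $\eta^{(n)}(x)=2\sin(2\pi qx+\phi_q)+o(1)$ uniformly in $x$, for some constants $\phi_q$. It follows that
\[
\Big|\int_\bbT e^{i\eta^{(n)}(x)}\,dx\Big|\longrightarrow\Big|\int_\bbT e^{2i\sin2\pi x}\,dx\Big|<1 .
\]
On the other hand, \eqref{eq:cohom} gives $\kappa^ne^{i\eta^{(n)}(x)}=u(x+n\omega)\overline{u(x)}$. This tends to $1$ in $L^2$ because $\|n\omega\|_\bbT\to0$, which is a contradiction.
\end{proof}

\section{Zero-Measure Spectrum in the Critical Phase}\label{sec:zero}

\begin{proof}[Proof of Theorem~\ref{t:main}(b)]
Here $\tau=0$. By Theorem~\ref{t:cocycle}(a), $\Lambda_E(0)=\Lambda_*$ on $\Sigma_K$. If $\lambda\in\{a,|b|\}$, then $c$ has a real zero, and $\Sigma_K$ is a null set by Theorem~\ref{t:jacobi}(b).

Let $|b|<\lambda<a$, and suppose that $\Sigma_K$ has positive measure. By Theorem~\ref{t:jacobi}(c), some $E\in\Sigma_K$ satisfies \eqref{eq:rot}. For small $|y|$, the Lyapunov exponent of $A_E^\bbR(\cdot+iy)$ is then $2\pi\big|\im\int_\bbT\vartheta(x+iy)\,dx\big|=0$. By \eqref{eq:real}, this contradicts Theorem~\ref{t:cocycle}(b).

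So $\Sigma_K$ is a compact null set. An isolated point would be an eigenvalue of $K_\theta$, which Corollary~\ref{c:noeigen} excludes. By \eqref{eq:square}, $\Sigma$ is also a compact null set without isolated points.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}(c)]
Part (b) excludes absolutely continuous spectrum, and Corollary~\ref{c:noeigen} excludes eigenvalues.
\end{proof}

\section{The Extended and Localized Phases}\label{sec:noncritical}

In this section $\tau>0$. By Theorem~\ref{t:cocycle}(c), parts (c)--(e) of Theorem~\ref{t:jacobi} apply, with $h=\tau/(2\pi)$. In particular, $J_x$ has purely absolutely continuous spectrum for a.e.\ $x$, the measure $N$ is absolutely continuous, and $N$-almost every $E$ is reducible to rotations.

\subsection{Conditioning on the Energy}

Let $E$ satisfy \eqref{eq:rot}. Let $F_+(x)$ be the first entry of $B(x)(1,-i)^\top/\sqrt{|c(x-\omega)|}$, and put
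\begin{equation}\label{eq:Wpm}
F_-=\overline{F_+},\qquad W_\pm=\frac{\bar c}{|c|}\,\ee(\pm\vartheta),\qquad T_\pm=T_{W_\pm}.
\end{equation}
We claim that for every $x$ the two sequences
\begin{equation}\label{eq:basis}
\varphi^\pm_k(x)=(T_\pm^kF_\pm)(x),\qquad k\in\bbZ,
\end{equation}
form a basis of solutions of $J_x\varphi=E\varphi$.

To see this, consider first the equation with $|c|$ in place of $c$. A sequence $\chi$ solves it exactly when the vectors $\sqrt{|c(x_{k-1})|}\,(\chi_k,\chi_{k-1})^\top$ are propagated by $A_E^\bbR$. The vectors $(1,\mp i)^\top$ are eigenvectors of the rotation in \eqref{eq:rot}, with eigenvalues $\ee(\pm\vartheta)$. So the sequences $(T^k_{\ee(\pm\vartheta)}F_\pm)(x)$ form a basis of solutions of that equation. Multiplication by the cocycle generated by $\bar c/|c|$ turns them into solutions for $J_x$, which proves the claim.

Since $\vartheta$ is periodic, \eqref{eq:cw} gives
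\begin{equation}\label{eq:degW}
\deg W_\pm=-\deg c=\begin{cases}2,&\lambda<|b|,\\0,&\lambda>a.\end{cases}
\end{equation}

Now consider the measure $\mathfrak m(dt,dE)=\mu_t(dE)\,dt$ on $\bbT\times\bbR$. Its marginal in $E$ is $N$, which is absolutely continuous. We may therefore disintegrate it as
\[
\mathfrak m(dt,dE)=\nu_E(dt)\,dE,
\]
with finite measures $\nu_E$ on $\bbT$.

\begin{prop}\label{p:conditional}
The following holds for all $E$ outside a Lebesgue null set. If $E$ satisfies \eqref{eq:rot} and $T_\pm=\int_\bbT\ee(t)\,\Pi_\pm(dt)$ are the spectral resolutions, then there are $p_\pm\in L^2(\bbT)$ such that
\[
\nu_E=\langle F_+,\Pi_+(\cdot)p_+\rangle+\langle F_-,\Pi_-(\cdot)p_-\rangle .
\]
\end{prop}

\begin{proof}
Let $\rho_{jk}(x,E)$ be a jointly measurable density of the measure $X\mapsto\langle\delta_j,\chi_X(J_x)\delta_k\rangle$. By Fubini's theorem, the following statements hold for a.e.\ $E$. For a.e.\ $x$, the matrix $\rho(x,E)$ is Hermitian, its columns solve $J_x\varphi=E\varphi$, and
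\begin{equation}\label{eq:rhocov}
\rho_{j+1,k+1}(x,E)=\rho_{jk}(x+\omega,E).
\end{equation}
Moreover, by \eqref{eq:dualmeasure},
\begin{equation}\label{eq:nuhat}
\int_\bbT\ee(-kt)\,\nu_E(dt)=\int_\bbT\rho_{0k}(x,E)\,dx\qquad\text{for all }k\in\bbZ .
\end{equation}

Fix such an $E$ satisfying \eqref{eq:rot}. Expanding in the basis \eqref{eq:basis}, we get
\[
\rho_{jk}(x,E)=\sum_{\sigma,\sigma'\in\{+,-\}}C_{\sigma\sigma'}(x)\,\varphi_j^\sigma(x)\,\overline{\varphi_k^{\sigma'}(x)},
\]
with uniquely determined measurable coefficients. We have $\varphi^\sigma_{j+1}(x)=W_\sigma(x)\varphi^\sigma_j(x+\omega)$. So \eqref{eq:rhocov} yields
\[
C_{\sigma\sigma'}(x+\omega)=W_\sigma(x)\overline{W_{\sigma'}(x)}\,C_{\sigma\sigma'}(x).
\]
By ergodicity, each $|C_{\sigma\sigma'}|$ is constant almost everywhere. Hence $p_{\sigma'}=\sum_\sigma C_{\sigma\sigma'}F_\sigma$ is bounded, and
\[
\int_\bbT\rho_{0k}(x,E)\,dx=\sum_{\sigma}\langle T_\sigma^kF_\sigma,p_\sigma\rangle=\sum_\sigma\int_\bbT\ee(-kt)\,\langle F_\sigma,\Pi_\sigma(dt)p_\sigma\rangle .
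\]
By \eqref{eq:nuhat}, the two measures in the statement have the same Fourier coefficients.
\end{proof}

\subsection{Spectral Consequences}

By Theorem~\ref{t:duality}(a), if $\mu_t$ is of a given type for a.e.\ $t$, then $K_\theta$ has spectrum purely of that type for a.e.\ $\theta$.

\begin{proof}[Proof of Theorem~\ref{t:main}(a)]
By \eqref{eq:degW} and Lemma~\ref{l:weighted}(a), the operators $T_\pm$ have purely absolutely continuous spectrum. By Proposition~\ref{p:conditional}, $\nu_E$ is absolutely continuous for $N$-a.e.\ $E$. So $\mathfrak m$ has a density with respect to $dt\,dE$, and $\mu_t$ is absolutely continuous for a.e.\ $t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}(e)]
By \eqref{eq:degW}, Lemma~\ref{l:weighted}(b), and Proposition~\ref{p:conditional}, $\nu_E$ is singular for $N$-a.e.\ $E$. So $\mathfrak m$ has no absolutely continuous part, and $\mu_t$ is singular for a.e.\ $t$. Proposition~\ref{p:liouville} excludes eigenvalues for every $\theta$.
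\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}(d)]
Here $\tau=\log(\lambda/a)>\beta(\omega)$. The function $\arg c=(\log c-\log c^\dagger)/(2i)$ is periodic and holomorphic in $2\pi|\im x|<\tau$. Use Theorem~\ref{t:jacobi}(c) if $\beta(\omega)=0$, and Theorem~\ref{t:jacobi}(e) with $\beta(\omega)<2\pi h'<\tau$ otherwise. In both cases we obtain a Borel set $\calG$ of full $N$-measure such that, for $E\in\calG$, Proposition~\ref{p:conditional} applies and $W_\pm$ satisfy the hypothesis of Lemma~\ref{l:weighted}(c).

For $E\in\calG$, write $W_\pm(x)=\ee(t_\pm)\zeta_\pm(x+\omega)/\zeta_\pm(x)$ and put $f_\pm=\zeta_\pm F_\pm$. These functions are analytic. By \eqref{eq:basis}, the sequences
\begin{equation}\label{eq:bloch}
k\mapsto\ee(kt_\pm)f_\pm(x_k)
\end{equation}
form a basis of solutions of $J_x\varphi=E\varphi$ for every $x$.

\smallskip
\noindent\emph{Pure point spectrum.} By Proposition~\ref{p:conditional} and Lemma~\ref{l:weighted}(c), $\nu_E$ is carried by the points $t=t_\pm-m\omega$ with $m\in\bbZ$. For each such $t$, the nonzero function $\ee(mx)f_\pm(x)$ is an eigenfunction of $\widehat K_t$ with eigenvalue $E$, by Theorem~\ref{t:duality}(b). Hence $\mathfrak m$ is carried by the set
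\[
\{(t,E):E\text{ is an eigenvalue of }\widehat K_t\}=\bigcup_{n\in\bbZ}\{(t,E):\mu_{t+n\omega}(\{E\})>0\}.
\]
This set is Borel, because $\mu_t(\{E\})$ is upper semicontinuous in $(t,E)$. For fixed $t$ it contains only countably many $E$. By Fubini's theorem, $\mu_t$ is pure point for a.e.\ $t$.

\smallskip
\noindent\emph{Exponential decay.} Since $N(\bbR\setminus\calG)=0$, for a.e.\ $t$ all eigenvalues of $\widehat K_t$ lie in $\calG$. Let $\widehat K_tf=Ef$ with $E\in\calG$. Expanding in the basis \eqref{eq:bloch}, we have for a.e.\ $x$ and all $k$
\[
\ee(kt)f(x_k)=\sum_{\sigma}r_\sigma(x)\,\ee(kt_\sigma)f_\sigma(x_k),
\]
with measurable coefficients $r_\sigma$. Comparing this identity at $(x,k+1)$ and at $(x+\omega,k)$ gives $r_\sigma(x+\omega)=\ee(t_\sigma-t)r_\sigma(x)$. So each $r_\sigma$ is a constant multiple of a character. Therefore $f=r_+f_++r_-f_-$ is analytic. For $t=2\theta$, the entries of the eigenvector $\calF_\theta^*f$ of $K_\theta$ have the same moduli as the Fourier coefficients of $f$, and so they decay exponentially. The statement for $H_\theta$ follows from \eqref{eq:square}.
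\end{proof}

\end{document}
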